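\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\cc}{\mathfrak c}
\newcommand{\W}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
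\newcommand{\vp}{\varphi}
\newcommand{\hv}{h^\vee}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Quantum Drinfeld--Sokolov hierarchies for affine $\W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local Hamiltonians of the generalized Drinfeld--Sokolov hierarchies lift to commuting integrals of motion of the quantum affine $\W$-algebras $\W^k(\g,f)$. By the classification of De Sole, Jibladze, Kac and Valeri, this applies to every simple Lie algebra $\g$ and every non-zero nilpotent $f$, apart from at most seven orbits. The proof extends to currents in two variables the method of Frenkel and Teleman, who identified the first differential of the PBW spectral sequence of the vacuum module with the de Rham differential.
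\end{abstract}

\maketitle

\section*{Introduction}

A simple Lie algebra $\g$ and a nilpotent element $f\neq0$ determine the affine $\W$-algebra $\W^k(\g,f)$, a vertex algebra depending on a level $k$ \cite{KRW,KW}. As $k\to\infty$ it degenerates to the classical $\W$-algebra, which carries the generalized Drinfeld--Sokolov hierarchies. These are built from Lax operators $\pa_t+f+q+zE$, where $E$ is a suitable homogeneous element of $\g$ (see Section \ref{cl DS}). They were introduced in \cite{DS} for principal $f$ and extended in \cite{GHM,DKV}. According to \cite{DJKV}, an infinite hierarchy of this kind exists for every $f$, except possibly for one orbit in $G_2$, one in $F_4$ and five in $E_8$.

The quantization problem asks whether the Hamiltonians of these hierarchies are limits of commuting elements of the Lie algebra $\W^k/T\W^k$, where $T$ is the translation operator. Feigin and Frenkel \cite{FF1} treated principal $f$, using screening operators and a resolution over a quantum group. The resulting quantum KdV systems are the subject of \cite{BLZ} and of much later work. Commuting families are also known for several series of deformed $\W$-algebras of classical type, see for instance \cite{FJM,JK}. We know of no result for general $f$.

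Here we solve the problem for all $\g$, $f$ and $E$. Every Hamiltonian of the hierarchy has a quantization depending rationally on $k$, and these quantizations commute (Theorem \ref{main}). The element $f+E$ need not be regular or semisimple. By specialization we obtain, at every level $k\in\C$, a commuting family which in each spin is at least as large as the classical one (Corollary \ref{all levels}). We do not discuss the spectrum of these operators.

Our method comes from the computation of the self-extensions of the vacuum module by Frenkel and Teleman \cite{FT}. They pass to the associated graded of the PBW filtration, whose cohomology is the algebra of differential forms on the local Hitchin space \cite{FGT}. They then observe that the first differential obeys the Leibniz rule and is a multiple of the de Rham differential. Away from the critical level it therefore kills all higher cohomology.

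We apply this idea to a current $I(z,t)$ which also depends on a spectral parameter $z$, and whose level is a function $\vp(z)$. In low degrees the classical cohomology is again described by the Hitchin space. The first differential is again a derivation, and it consists of the de Rham term of \cite{FT} and a one-loop correction. We show that its cohomology vanishes where the higher obstructions to quantization lie. Hence an invariant function on $\g$ can be quantized as soon as it satisfies one linear differential equation. We substitute the Lax matrix into the resulting densities and take residues in $z$. This gives the integrals of motion.

Several ingredients are taken from elsewhere. Feigin and Frenkel \cite{FF2} proposed to view soliton hierarchies as affine Gaudin models. The use of twisted derivatives in $z$, and the commutativity of the quadratic Gaudin densities modulo such derivatives, are due to Lacroix, Vicedo and Young \cite{LVY1,LVY2}. The vertex algebra $\V_z$ below is the space of meromorphic states of \cite{FY}. The densities considered in \cite{LVY1,LVY2,FY} are polynomial, whereas ours have to be transcendental. Our differential equation is a version of Dubrovin's equation for twisted periods \cite{Du,FS}. The vanishing argument is in the spirit of the deformation theory of systems of hydrodynamic type \cite{DLZ}.

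Section \ref{classical} describes the classical cohomology. Section \ref{gaudin} constructs the quantum complex, and Section \ref{first} studies its first differential. In Section \ref{densities} we quantize invariant functions and prove that the results commute. Section \ref{cl DS} recalls the classical hierarchies, and Section \ref{W} contains the main theorem.

\section{Cohomology of the classical current algebra}\label{classical}

Let $G$ be the simply connected group of $\g$, $\h$ a Cartan subalgebra and $W$ the Weyl group. We identify $\g^*$ with $\g$ by the form for which $\tr(\ad u\ad u')=2\hv(u,u')$. Homogeneous generators $P_1,\dots,P_\ell$ of $\C[\g]^G$ give coordinates $v^i$ on $\cc=\h/W$. Our ground ring is the local ring $R=\C[\hbar]_{(\hbar)}$.

Let $A$ be the algebra of differential polynomials over $R$, with respect to two commuting derivations $\pa$ and $T$, in a $\g$-valued field $I$ and a scalar field $\vp$ with $T\vp=0$. We think of $I$ as a point of $\g[[z,t]]$, with $\pa=\pa_z$ and $T=\pa_t$, and we write $I_u=(I,u)$. Put $C^0=A$. Let $C^1$ consist of the expressions with coefficients in $A$ which are linear in a further $\g$-valued field $\la$ and its derivatives. Define $C^2$ likewise, using two fields $\la,\la'$. The Lie algebra $\g[[z,t]]$ acts on $A$ by $\la\cdot I=[I,\la]$, with Chevalley differential
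$$
Q_0X=\la\cdot X,\qquad
Q_0\omega=\la'\cdot\omega(\la)-\la\cdot\omega(\la')+\omega([\la,\la']).
$$
The word \emph{cocycle} will always refer to $Q_0$.

The \emph{order} of a monomial is the number of symbols $T$ in it. Its \emph{$z$-weight} is the number of symbols $\pa$ and $\vp$. Let $\EE$ be the Euler derivation which counts the degree in $I$.

Fix $\La\in\h$, with stabilizer $W_\La$ and image $v_0\in\cc$. With $a$ denoting the variable in $\h$, put
$$
\OO=R[[v-v_0]]=R[[a-\La]]^{W_\La},\qquad
\OO^\sharp=R[[a-\La]]\Big[\prod\nolimits_{\al>0}\al(a)^{-1}\Big].
$$
Both rings are flat over $R[\cc]$, and vector fields on $\cc$ act on them. From now on $A$ and $C^p$ are tensored with $\OO$ over $R[\cc]$, unless we speak of polynomial elements. A superscript $\sharp$ means that $\OO^\sharp$ is used instead. Let $\ZZ\subset A$ be generated over $\OO$ by $\vp$, the $v^i=P_i(I)$ and their derivatives.

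Let $\rho$ be the operation of restricting all fields to $\h$-valued ones, with $I=a$. It produces \emph{abelian cochains}, with coefficients in $\ZZ^\sharp$, and $\rho Q_0=0$. Over $\OO^\sharp$ we may trade the $\h$-valued field $\la$ for scalar fields $\eta^i$ by setting
\begin{equation}\label{eta}
\la=\sum\nolimits_i\eta^i\,\nabla P_i(a).
\end{equation}
The next lemma is an analogue in two variables of part of the theorem of \cite{FGT}.

\begin{lem}\label{cl coh}
\begin{enumerate}
\item The cocycles in $C^0$ form the algebra $\ZZ$.
\item If $\omega\in C^1$ is a cocycle, then $\rho\omega$, written in terms of $\eta$, has coefficients in $\ZZ$.
\item If moreover $\rho\omega=0$, then $\omega=Q_0X$. If $\omega$ is homogeneous for the order, the $z$-weight or $\EE$, then $X$ can be chosen so as well.
\item For $P\in\OO$ the cochains $(\nabla P,\pa\la)$ and $(\nabla P,T\la)$ are cocycles. Over $\OO^\sharp$, the restrictions of $1$-cocycles are exactly the abelian cochains in which $\la$ occurs only differentiated.
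\end{enumerate}
\end{lem}

\begin{proof}
By flatness it suffices to prove (1)--(3) for polynomial cochains. We may work modulo $(z,t)^N$, which we indicate by a subscript $N$. By \cite{Ko}, there is a slice $\mathcal S\simeq\cc$ such that $G\times\mathcal S\to\g$ is smooth and its image has a complement of codimension three. The same then holds for $\mu:G_N\times\mathcal S_N\to\g_N$. An invariant function is thus determined by its restriction to $\mathcal S_N\simeq\cc_N$, which proves (1).

The group $G_N$ is an extension of $G$ by a unipotent group. Hence $\omega$ integrates to a polynomial function $c(g,I)$ with $c(gg',I)=c(g,g'I)+c(g',I)$. On the stabilizer of $I$ this is a homomorphism, and it is invariant under simultaneous conjugation. Therefore $\omega(\sum\eta^i\nabla P_i(I))$ has invariant coefficients, which gives (2).

Suppose that $\rho\omega=0$. A point of $\g_N$ with regular semisimple leading term is conjugate to a point of $\h_N$, and its stabilizer is connected. So $c$ vanishes on the stabilizers of such points. Consequently the two pullbacks of $c|_{G_N\times\mathcal S_N}$ to the fiber square of $\mu$ agree over the regular semisimple locus. By smoothness they agree everywhere. This function therefore descends to the image of $\mu$ and extends to $\g_N$. Up to sign, it is a primitive of $\omega$.

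There is a unique primitive whose $G$-average vanishes on $\mathcal S_N$. This condition is $\C[\cc]$-linear. It respects the three gradings, since a dilation composed with a suitable element of $G$ preserves $\mathcal S$. This proves (3).

The first claim of (4) follows from the equivariance of $\nabla P$. Over $\OO^\sharp$ we may take $P$ linear in $a$, so $\pa\la$ and $T\la$ are restrictions of cocycles. Cocycles are stable under $\pa$, $T$ and $\ZZ^\sharp$. Conversely, a cocycle is exact on the constant subalgebra $\g$ by Whitehead's lemma, so $\rho\omega$ vanishes for constant $\la$.
\end{proof}

Fix a unit $\nu\in R$ and put $D=\pa-\nu\vp$. We write $\equiv$ for equality modulo the images of $D$ and $T$. Thus we consider integrals with the weight $\exp(-\nu\int\vp)$. Adjoints and variational derivatives are taken accordingly, with $\pa^*=-D$ and $T^*=-T$. A cochain in $C^1$ or $C^2$ is equivalent to a unique one in which $\la$ is not differentiated.

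We use two standard consequences of the homotopy formula for the dilation of $v-v_0$ (see \cite{Ol}). An element of $\ZZ$ of positive order is $\equiv0$ if its variational derivatives vanish. A vector $\Psi\in\ZZ^\ell$ is a variational derivative if its linearization $\DD_\Psi$ is self-adjoint.

Put $\NN\omega=(I,\delta\omega/\delta I)$. This operator kills the images of $D$ and $T$, and $\NN\omega\equiv\EE\omega$. It commutes with $\EE$ and $\rho$. It also commutes with $Q_0$, because the variational derivative is equivariant. Together with Lemma \ref{cl coh}(3), these facts give the following.

\begin{lem}\label{strict}
Let $\omega\in C^1$ satisfy $Q_0\omega\equiv0$ and $\EE\omega\equiv\gamma\omega$, with $\gamma$ a unit of $R$. Then $\gamma^{-1}\NN\omega$ is a cocycle equivalent to $\omega$. If also $\rho\omega\equiv0$, this cocycle equals $Q_0X$ for some $X$ with $\EE X=\gamma X$.
\end{lem}

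\section{Generalities on Gaudin vertex algebras}\label{gaudin}

Given variables $w_1,\dots,w_r$, the functions $(w_i-\zeta)^{-j}$ of $\zeta$, for $j\geq1$, span an algebra $\mathcal U$ over $R[(w_i-w_j)^{\pm1}]$. Let $\wh\g$ be the affine algebra of $\g$, and multiply the bracket of $\wh\g\otimes\mathcal U$ by $\hbar$. Let $\V_{w_1,\dots,w_r}$ be the module induced from the trivial representation of $\g[t]\otimes\mathcal U$. It is a vertex algebra, with commuting derivations $T$ and $\pa_{w_i}$.

We write $I_{u,p}(w)$ for $ut^p\otimes(w-\zeta)^{-1}$, and $\vp(w)$ for the corresponding central element. With $s=w-z$ we have
\begin{equation}\label{rel}
[I_{u,p}(w),I_{u',p'}(z)]=\hbar\big(\bar I_{[u,u'],p+p'}+p\,\delta_{p,-p'}(u,u')\,\bar\vp\big),
\end{equation}
where $\bar I=(I(z)-I(w))/s$ and $\bar\vp=(\vp(z)-\vp(w))/s$. For $w=z$ these are to be read as $-\pa I$ and $-\pa\vp$.

Symmetrization of the negative modes identifies $\V_z$ with the polynomial part of $A$, the mode $I_{u,-p-1}$ corresponding to $T^pI_u/p!$. When there are several points, the letters $w,w'$ will denote auxiliary ones. We then symmetrize separately the modes at $w'$, those at $w$, and all the remaining ones, and we multiply the results in this order. These identifications commute with $T$, with the derivatives in the points, and with $G$.

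The conformal weight is the sum of the degree and the order, and each commutator lowers the degree. Hence $X_{(-1)}Y$ is the commutative product plus terms of higher order. Similarly, $\hbar^{-1}X_{(0)}Y$ is the Poisson bracket defined by the first term of \eqref{rel}, plus terms of higher order. A term which raises the order by $i$ involves at most $i+1$ commutators, so it is a bidifferential operator. Therefore all operations, and all identities between them, extend to formal sums $\sum_{r\geq0}X_r$, where $X_r$ has order $r$ and coefficients in $\OO$ or $\OO^\sharp$ (compare \cite{AKM}). We use this extension without further comment.

Let $u_i$ be an orthonormal basis of $\g$. The state $H(w)=\frac12(I(w),I(w))$ defines a derivation
\begin{equation}\label{Hw}
\HH_w=\hbar^{-1}H(w)_{(0)}=\hbar^{-1}\sum_i\sum_{p\geq0}I_{u_i,-p-1}(w)\,I_{u_i,p}(w).
\end{equation}
Put $D_w=\hbar\hv\pa_w-\vp(w)$. We embed $C^1$ in $\V_{w,z}$ by
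$$
\la=I(w)/(w-z).
$$
This embedding has a left inverse $\pi$, defined as follows. Set $\vp(w)$ and its derivatives to zero, keep the part linear in $I(w)$, replace $I(w)$ by $\sum_j\pa^j\la\,(w-z)^j/j!$, and take the residue at $w=z$. The map $\pi$ is $A$-linear, commutes with $\pa$ and $T$, and kills the image of $D_w$. Define $Q=\pi\HH_w:C^0\to C^1$.

\begin{lem}\label{normal}
For $X\in\V_z$ the difference $\HH_wX-QX$ lies in the image of $D_w$. Moreover:
\begin{enumerate}
\item $Q=\sum_{i\geq0}Q_i$, where $Q_0$ is as before, and $Q_i$ raises the order and the $z$-weight by $i$ and lowers the degree by $i$.
\item Modulo $\hbar$, $Q$ is the derivation $I\mapsto[I,\la]+\vp T\la$.
\item If $\pa\la=0$, then $QX=\hbar^{-1}\sum_{i,p}\frac1{p!}(T^p\la,u_i)\,J_{u_i,p}X$. Here $J_{u,p}$, $p\geq0$, kills the vacuum, and
$$
[J_{u,p},I_{u',p'}]=\hbar\big(I_{[u,u'],p+p'}+p\,\delta_{p,-p'}(u,u')\vp\big).
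$$
\end{enumerate}
\end{lem}

\begin{proof}
From \eqref{rel}, \eqref{Hw} and $\sum_i[u_i,[u_i,u]]=2\hv u$ we find
\begin{equation}\label{lax}
\HH_wI(z)=[I(z),\la]+\big(\vp(z)+\hbar\hv\pa\big)T\la+D_wT\la,
\end{equation}
where $\la$ stands on the left in the normally ordered product. Apply the derivation $\HH_w$ to a monomial $X$. The last term of \eqref{lax} contributes an element of the image of $D_w$. Each of the other contributions contains a single mode of $I(w)$, with no $w$-derivative, times a negative power of $s$.

Move this mode to the left if it is negative, and to the right otherwise. By \eqref{rel}, each commutator raises the order of the pole and creates no $w$-derivative. Thus $\HH_wX=\omega+Y+D_wY'$, where $\omega\in C^1$ and $Y$ does not involve $I(w)$.

The projection onto the terms of degree zero in $I(w)$ commutes with $D_w$. It kills $\HH_wX$ by \eqref{Hw}, and it kills $\omega$. So $Y$ lies in the image of $D_w$, and $\omega=QX$.

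Part (1) follows from the conformal grading and from homogeneity under rescaling of $w$ and $z$. Part (2) follows from \eqref{lax}, since $\V_{w,z}$ is commutative modulo $\hbar$. The terms of $QX$ without $\pa\la$ are those with a simple pole in $s$. They are obtained from \eqref{lax} by treating $\la$ as a central field, and this gives (3).
\end{proof}

For $y_1,y_2,y_3\in\h$ put
$$
F(y_1,y_2,y_3)=\sum_{\al>0}\frac{\al(y_1)\al(y_2)\al(y_3)}{\al(a)},\qquad\text{so that}\quad F(y_1,y_2,a)=\hv(y_1,y_2).
$$

\begin{lem}\label{one loop}
Let $P$ be an invariant polynomial in $I(z)$. Then $\HH_wP$ has no term of order zero. The restriction of its term of order one to $\h$-valued fields is the sum of $D_w(\nabla P,T\la)$ and
\begin{equation}\label{Q1}
\rho Q_1P=\vp\,(\nabla P,T\la)+\hbar F(\nabla P,\pa\la,Ta)-\hbar F(\nabla P,T\la,\pa a).
\end{equation}
\end{lem}

\begin{proof}
Write $b=I(w)$ and $g=\nabla P$, and let $P''$ be the Hessian. The leading term does not depend on the ordering, so in this proof we symmetrize all modes together. Only $p=0$ and $p=1$ in \eqref{Hw} contribute in orders at most one.

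By the invariance of $P$, the state $\hbar^{-1}I_{u_i,0}(w)P$ is $Y_i=-s^{-1}(u_i,[g,b])$. Left multiplication by $I_{u_i,-1}(w)$ gives the commutative product, plus half the commutator, plus terms of higher order. The sum of the commutative products is $-s^{-1}(b,[g,b])=0$. The commutator sends $b$ to $\hbar[u_i,T\pa_wb]$ and $I(z)$ to $-\hbar[u_i,T\bar I]$. So $p=0$ contributes
$$
\hbar s^{-1}\Big(\hv(g,T\pa_wb)+\tfrac12\tr\big(\ad b\;P''\ad T\bar I\big)\Big).
$$
The operator $I_{u_i,1}(w)$ acts either through the central term or through two successive commutators. So $p=1$ contributes
$$
\bar\vp\,(g,Tb)-\tfrac\hbar2\tr\big(P''\ad\pa\bar I\;\ad Tb\big).
$$
At $a\in\h$ the Hessian acts on the root space $\g_\al$ by $\al(g)/\al(a)$. The two half-traces therefore restrict to $F(g,b,T\bar I)$ and $F(g,Tb,\pa\bar I)$. Insert $\bar I=(a-b)/s$. The terms quadratic in $b$ cancel, and there remains
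$$
\bar\vp\,(g,Tb)+\hbar\hv\,\pa_w\frac{(g,Tb)}s+\hbar\frac{F(g,b,Ta)}{s^2}-\hbar\frac{F(g,Tb,\pa a)}s .
$$
Since $\la=b/s$ and $\pa\la=b/s^2$, this is the stated expression.
\end{proof}

For $\omega\in C^1$ define
$$
Q\omega=\pi\big(\HH_{w'}\omega(w)-\HH_w\omega(w')\big)\in C^2 .
$$
Here $\pi$ takes the residue first at $w'=z$ and then at $w=z$, and it kills the images of $D_w$ and $D_{w'}$. The identity
$$
\frac1{w'-w}\Big(\frac1{w-z}-\frac1{w'-z}\Big)=\frac1{(w-z)(w'-z)}
$$
shows that, already before $\pi$ is applied, the order-preserving part of this operator is $Q_0$.

\begin{prop}\label{square}
The composition $Q^2:C^0\to C^2$ is zero.
\end{prop}

\begin{proof}
The state $\HH_wH(z)$ is $G$-invariant of conformal weight three. So it has no terms of degree less than two, and it is determined by its restriction to $\h$. By Lemma \ref{one loop} it equals
$$
D_w(I,T\la)-\big(\hbar\hv\pa-\vp(z)\big)(I,T\la)+\hbar\hv\,T(I,\pa\la).
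$$
This is the relation of \cite{LVY2}. It shows that $[\HH_{w'},\HH_w]X$ lies in the sum of the images of $D_w$ and $D_{w'}$. Now apply Lemma \ref{normal} and $\pi$.
\end{proof}

\section{The first differential}\label{first}

If $X\in\ZZ$, then $Q_1X$ is a cocycle, because $Q_0Q_1+Q_1Q_0=0$. Write $\delta X=\delta_\la X$ for $\rho Q_1X$. The following lemma is the counterpart of the Leibniz rule in \cite{FT}.

\begin{lem}\label{leibniz}
The map $\delta$ is a derivation of $\ZZ^\sharp$ which kills $\vp$. It extends to a map from abelian $1$-cochains to abelian $2$-cochains, commuting with $\pa$ and $T$, such that $\delta^2=0$, $\delta\rho\omega=\rho Q_1\omega$ for every cocycle $\omega$, and
\begin{equation}\label{leib}
\delta(X\omega)=\delta_{\la'}X\cdot\omega(\la)-\delta_\la X\cdot\omega(\la')+X\,\delta\omega .
\end{equation}
\end{lem}

\begin{proof}
The order-preserving part of $\HH_w$ takes values in expressions which vanish on $\h$-valued fields. Hence $\rho Q_1$ of a cocycle may be computed from any state whose leading term is that cocycle. For a product of cocycles we choose the normally ordered product. Since $\HH_w$ is a derivation of this product, we obtain the first assertion, and also \eqref{leib} for $\rho Q_1$ on cocycles.

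By Proposition \ref{square} we have $\rho Q_1Q_0=0$, and $\rho Q_1Q_1X=0$ for $X\in\ZZ^\sharp$. By Lemma \ref{cl coh}, the map $\rho Q_1$ thus descends to a map $\delta$ on the abelian cochains in which $\la$ occurs only differentiated.

Abelian $2$-cochains form a free $\C[\pa,T]$-module, generated by the terms in which $\la$ is not differentiated. Since $T\delta(\pa\la)=\pa\delta(T\la)$, there is a $\beta$ with $\delta(\pa\la)=\pa\beta$ and $\delta(T\la)=T\beta$. Put $\delta\la=\beta$ and extend by \eqref{leib}.
\end{proof}

In particular, formula \eqref{Q1} holds for all $P\in\OO$. In the variables \eqref{eta} it gives
$$
\delta v=L\eta,\qquad L=\sA\,T+\sB\,\pa+\mathsf C,
$$
where $\mathsf C$ has order one and
$$
\sA=\vp\,\big((\nabla P_i,\nabla P_j)\big)-\hbar\,\sM(\pa v),\qquad \sB=\hbar\,\sM(Tv).
$$
Here $\sM(\dot v)_{ij}=F(\nabla P_i,\nabla P_j,\dot a)$, where $\dot v$ is the image of the tangent vector $\dot a$. By Lemma \ref{cl coh}(2), the entries of these matrices are polynomial in $v$. For $Y\in\ZZ$ we have $\delta Y\equiv\eta\cdot L^*(\delta Y/\delta v)$.

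\begin{lem}\label{poles}
If $\Psi\in\ZZ[(\det\sA)^{-1}]^\ell$ and $L^*\Psi\in\ZZ^\ell$, then $\Psi\in\ZZ^\ell$.
\end{lem}

\begin{proof}
The ring $\ZZ$ is factorial. We first show that no prime of $\OO$ divides $\det\sA$. Such a prime would divide both the discriminant $\disc=\det((\nabla P_i,\nabla P_j))$ and $\hbar^\ell\det\sM$. Now $\det\sM=\disc\cdot\det F(\cdot,\cdot,\dot a)$. The differential of this function of $\dot a$ at $\dot a=a$ is
$$
(\hv)^{\ell-1}\disc\cdot\sum\nolimits_{\al>0}(\al,\al)\,d\al/\al .
$$
At a generic point of the mirror $\al=0$ this is a non-zero multiple of $d(\al^2)$, which is a non-zero covector on $\cc$. So $\disc$ and the coefficients of $\det\sM$ generate an ideal of height at least two. By flatness they do so in $\OO$ too. As $\hbar$ does not divide $\disc$, the claim follows.

The polynomial $\det\sA$ is homogeneous of degree $\ell$ in $(\vp,\pa v)$, and the coefficient of $\vp^\ell$ is non-zero. Hence each prime factor $\varpi$ of $\det\sA$ depends on $\vp$. Suppose that $\Psi=\varpi^{-p}\Psi'$ with $p\geq1$, where $\Psi'$ is regular and non-zero along $\varpi=0$. The most singular term of $L^*\Psi$ gives
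$$
(T\varpi\cdot\sA+\pa\varpi\cdot\sB)\,\Psi'=0\pmod\varpi .
$$
The determinant of this matrix is a polynomial in $\pa\vp$ with leading coefficient $(\pa\varpi/\pa\vp)^\ell\det\sB$. This coefficient is not divisible by $\varpi$, a contradiction.
\end{proof}

We can now prove the vanishing statement. It plays the role of the acyclicity of the de Rham complex in \cite{FT}.

\begin{prop}\label{vanishing}
\begin{enumerate}
\item The operator $L^*$ is injective on vectors of positive order. In particular, if $Y\in\ZZ$ has positive order and $\delta Y\equiv0$, then $Y\equiv0$.
\item Let $\omega\in C^1$ be a cocycle of order and $z$-weight $r+1\geq2$ such that $\rho Q_1\omega\equiv0$. Then $\rho\omega\equiv\delta Y$ for some $Y\in\ZZ$ of order and $z$-weight $r$.
\end{enumerate}
\end{prop}

\begin{proof}
Define the \emph{length} of a monomial to be the number of its factors $\pa^jT^pv^i$ with $p\geq1$. Let $T_0$ be the length-preserving part of $T$. It kills the elements of length zero and is injective in positive length. It comes from a $\C$-linear map by extension of scalars, so an element which lies in its image over $\OO^\sharp$ already does so over $\OO$. The part of lowest length of $L^*\Psi$ is $-\sA T_0$ applied to the part of lowest length of $\Psi$. This proves (1).

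For (2), write $\rho\omega\equiv\eta\cdot\Gamma$ with $\Gamma\in\ZZ^\ell$. We solve $L^*\Psi=\Gamma$ with $\det\sA$ inverted, by induction on the length. Suppose that $\Gamma=L^*\Psi+\Gamma'$, where all terms of $\Gamma'$ have length at least $l\geq1$. Let $\Gamma'_l$ be the part of length $l$. It suffices to show that $\Gamma'_l=T_0\Gamma''$, since we may then replace $\Psi$ by $\Psi-\sA^{-1}\Gamma''$. For $l=1$ this is clear, because $\Gamma'_1$ is linear in the variables $\pa^jT^{r+1}v^i$ and $r\geq1$.

Let $l\geq2$. Apply $\delta$ to the relation $\eta\cdot\Gamma'\equiv\rho\omega-\Psi\cdot L\eta$. Use \eqref{leib} and $\delta(L\eta)=\delta^2v=0$, and integrate by parts so that $\eta$ is not differentiated. We obtain an identity of matrix differential operators acting on $\eta'$:
\begin{equation}\label{WZ}
\DD_{\Gamma'}L+\beta_{\Gamma'}=L^*\big(\DD_{\Gamma'}^*-(\DD_\Psi-\DD_\Psi^*)L\big).
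\end{equation}
Here $\beta_{\Gamma'}$ comes from the term $\Gamma'\cdot\delta\eta$, so its coefficients have length at least $l$.

Filter operators by the length of their coefficients. In the associated graded ring, $T$ becomes an element $\tau$ which commutes with $\pa$ and satisfies $[\tau,X]=T_0X$. The leading terms of $L$ and $L^*$ are $\sA\tau$ and $-\tau\sA$, and these are not zero divisors. So the leading term of the right side of \eqref{WZ} is divisible by $\tau$ on the left. The left side has length at least $l-1$, and its part of length $l-1$ is $\DD^1\tau^2\sA$, where
$$
\DD^1=\sum_{j\geq0,\;p\geq1}\frac{\pa\Gamma'_l}{\pa(\pa^jT^pv)}\,\pa^j\tau^{p-1}.
$$
Write $\DD^1=\sum_jc_j\pa^j+\tau\DD^2$, with matrices $c_j$ of length $l-1$. Modulo operators divisible by $\tau$ on the left, we have $c_j\tau=-T_0c_j$. Hence $\sum_j(T_0^2c_j)\pa^j\sA=0$. Since $l-1\geq1$, all $c_j$ vanish. Euler's identity now gives
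$$
l\,\Gamma'_l=\DD^1(Tv)=T_0\big(\DD^2(Tv)\big),
$$
where $\tau$ acts as $T_0$. This completes the inductive step.

The length cannot exceed the order, so we arrive at $\Gamma=L^*\Psi$ with $\Psi$ of order $r$. By (1) the vector $\Psi$ is unique, so it has $z$-weight $r$. By Lemma \ref{poles} it lies in $\ZZ^\ell$. Finally, \eqref{WZ} with $\Gamma'=0$ gives $L^*(\DD_\Psi-\DD_\Psi^*)L=0$. Thus $\DD_\Psi$ is self-adjoint, and the homotopy formula gives $Y$ with $\Psi=\delta Y/\delta v$.
\end{proof}

\section{Quantization of invariant functions}\label{densities}

Put $\gamma_r=1-r+\hbar\nu\hv$. This is a unit of $R$ for $r\neq1$. We first find the functions to be quantized.

\begin{lem}\label{period}
For $\xi\in\h^{W_\La}$ there is a $P\in\OO$ such that
\begin{equation}\label{twisted}
P''(y,y')=\hbar\nu\,F(\nabla P,y,y')\qquad(y,y'\in\h),
\end{equation}
$\EE P=\gamma_0P$, and $P=(a,\xi)$ modulo $\hbar$.
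\end{lem}

\begin{proof}
Let $K=\hbar\nu\sum_{\al>0}(\al\otimes\al)\,d\al/\al$. The sum of $\al\otimes\al$ over the roots in a plane commutes with the reflections in these roots, and hence with each summand. So $K\wedge K=0$, and the connection $d-K$ is flat. Let $\theta$ be the vector field $a-\La$. The value of $K(\theta)$ at $\La$ is $K_0=\hbar\nu\sum\al\otimes\al$, summed over the positive roots with $\al(\La)=0$.

We have $K_0\xi=0$, and $j-K_0$ is invertible over $R$ for $j\geq1$. So the equation $\theta\,\Xi=K(\theta)\Xi$ has a unique $\h$-valued power series solution with $\Xi(\La)=\xi$. This solution is $W_\La$-equivariant, and hence $\Omega=d\Xi-K\Xi$ has no poles.

Since $\iota_\theta\Omega=0$ and $d\Omega=K\wedge\Omega$, the Lie derivative of $\Omega$ along $\theta$ is $K(\theta)\Omega$. Looking at the lowest term, we get $\Omega=0$. Thus $\Xi$ has a symmetric Jacobian and is homogeneous of degree $\hbar\nu\hv$. Take $P=\gamma_0^{-1}(a,\Xi)$. Then $\nabla P=\Xi$.
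\end{proof}

Call a cochain \emph{of type $r$} if it has order $r$ and $z$-weight $r$, and is annihilated by $\EE-\gamma_r$ modulo the images of $D$ and $T$. By Lemma \ref{normal}(1), the operator $Q_i$ takes type $r$ to type $r+i$.

\begin{thm}\label{existence}
For $P$ as in Lemma \ref{period} there is a formal sum $S=\sum_{r\geq0}S_r$, with $S_r\in A$ of type $r$, such that $S_0=P$ and $QS\equiv0$.
\end{thm}

\begin{proof}
We remove the first obstruction by means of \eqref{twisted}, and all later ones by means of Proposition \ref{vanishing}.

We have $Q_0P=0$. The cochain
$$
Q_1P+\nu^{-1}D(\nabla P,T\la)-\nu^{-1}T(\nabla P,\pa\la)
$$
is a cocycle by Lemma \ref{cl coh}(4). By \eqref{Q1}, its restriction to $\h$ is $B(\pa a,T\la)-B(Ta,\pa\la)$, where $B=\nu^{-1}P''-\hbar F(\nabla P,\cdot,\cdot)$. This vanishes by \eqref{twisted}. So the cocycle equals $Q_0X$ with $X$ of type $1$, and $Q(P-X)\equiv0$ in orders at most one.

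Now let $r\geq1$, and suppose that $S$ is a sum of terms of types $0,\dots,r$ with $QS\equiv0$ in orders at most $r$. Let $\omega$ and $\omega'$ be the components of $QS$ of orders $r+1$ and $r+2$. Proposition \ref{square} gives
$$
Q_0\omega\equiv0,\qquad Q_1\omega+Q_0\omega'\equiv0 .
$$
Since $\gamma_{r+1}$ is a unit, Lemma \ref{strict} allows us to replace $\omega$ by an equivalent cocycle. Then $\rho Q_1\omega\equiv0$, so $\rho\omega\equiv\delta Y$ with $Y\in\ZZ$ as in Proposition \ref{vanishing}(2). We have
$$
\delta(\EE-\gamma_r)Y=(\EE-\gamma_{r+1})\delta Y\equiv0,
$$
so $Y$ has type $r$ by Proposition \ref{vanishing}(1). Applying Lemma \ref{strict} again, we get $\omega-Q_1Y\equiv Q_0X$ with $X$ of type $r+1$. Then $Q(S-Y-X)\equiv0$ in orders at most $r+1$. Each component of $S$ is changed only finitely many times, and the theorem follows.
\end{proof}

After inverting $\hbar$ we may replace $S$ by the equivalent sum
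$$
\wt S=\sum\nolimits_r\gamma_r^{-1}\NN S_r .
$$
Only its term of order one can have a pole at $\hbar=0$, and $\EE\wt S_r=\gamma_r\wt S_r$ holds exactly. Lemma \ref{normal}(3) with constant $\la$ shows that $\g\cdot S\equiv0$, so $\wt S$ is $G$-invariant.

Let $\mathcal K\subset\OO$ be the span of the eigenfunctions of $\EE$ with eigenvalues in $R$. The algebra $\C[\g]$ is free over $\C[\cc]$ on a homogeneous basis \cite{Ko}. Hence $\wt S$ has coefficients in $\mathcal K[\hbar^{-1}]$.

\begin{thm}\label{commute}
Let $\wt S$ and $\wt S'$ correspond to $(\nu,\xi)$ and $(\nu',\xi')$, where $\nu+\nu'\neq0$. Then $Z=\wt S(y)_{(0)}\wt S'(z)$ lies in the sum of the images of
$$
D_y=\pa_y-\nu\vp(y),\qquad D_z=\pa_z-\nu'\vp(z),\qquad T,
$$
acting on states with coefficients in $(\mathcal K\otimes\mathcal K)[\hbar^{-1}]$.
\end{thm}

\begin{proof}
We invert $\hbar$ and work in $\V_{y,z}$ with coefficients in $\OO\otimes_R\OO$. The symbol $\equiv$ now refers to $D_y$, $D_z$ and $T$, and $\NN$ is the sum of the corresponding operators at the two points. The component $Z_r$ of order $r$ has total degree $1-r+\hbar(\nu+\nu')\hv$, which is invertible. So $Z_r$ is equivalent to a multiple of $\NN Z_r$, by an integration by parts which stays within $\mathcal K\otimes\mathcal K$. It therefore suffices to show that $Z_r\equiv0$ for all $r$.

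Up to a factor $\hbar$, the component $Z_0$ equals
$$
\frac{\big(I(z)-I(y),\,[\nabla P(I(y)),\nabla P'(I(z))]\big)}{y-z}.
$$
This is zero, because $\nabla P(I)$ commutes with $I$. Suppose that $r\geq1$ is minimal with $Z_r\not\equiv0$, and discard the lower components.

Since $\HH_w$ is a derivation, Lemma \ref{normal} and Theorem \ref{existence} give $\HH_wZ\equiv0$ modulo the image of $D_w$. Apply $\pi$, with the residue taken first at $w=y$ and then, separately, at $w=z$. In order $r$ we find that $Z_r$ is invariant, up to equivalence, under each of the two copies of $\g[[z,t]]$. Replacing $Z_r$ by a multiple of $\NN Z_r$, we may assume that $Z_r\in(\ZZ\otimes\ZZ)[(y-z)^{\pm1},\hbar^{-1}]$.

In order $r+1$ we apply $\rho$. By the argument of Lemma \ref{leibniz}, the residue at $w=z$ gives $L^*(\delta Z_r/\delta v(z))=0$, and similarly at $y$. The proof of Proposition \ref{vanishing}(1), with the length counted at both points, shows that both variational derivatives vanish. Hence $\NN Z_r=0$ and $Z_r\equiv0$, a contradiction.
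\end{proof}

\section{Classical Drinfeld--Sokolov hierarchies}\label{cl DS}

Include $f$ in an $\mathfrak{sl}_2$-triple $(e,2x,f)$. Let $\g=\bigoplus_{i\in\frac12\Z}\g_i$ be the eigenspace decomposition of $\ad x$, and put $\n=\g_{>0}$. The space $\g_{1/2}$ carries the symplectic form $(f,[\cdot,\cdot])$. Call $E\in\g_d$ \emph{admissible} if it commutes with $\g_{\geq1}$ and its centralizer in $\g_{1/2}$ is coisotropic. For instance, every element of the top degree is admissible. An admissible $E\neq0$ commutes with $e$, so $d\geq0$.

Fix such an $E$ and put $m=d+1$. Let $\La$ be the semisimple part of $f+E$, and choose $\h$ to contain it. Let $\mathfrak l$ be the centralizer of $\La$; its center is $\h^{W_\La}$. We have
$$
f+zE=z^{1/m}\Ad(z^{x/m})(f+E).
$$
For $n\in\frac12\Z_{>0}$, let $\mathfrak a_n$ be the space of those $\xi\in\h^{W_\La}$ for which
$$
\xi(z)=z^{n/m}\Ad(z^{x/m})\,\xi
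$$
is a Laurent polynomial in $z$.

The classical $\W$-algebra is the algebra of differential polynomials in a field $q$ with values in the centralizer $\g^e$. Give $z$ the degree $-m$, so that $f+zE$ has degree $-1$. The operator $\ad(f+zE)$ is invertible on the orthogonal complement of $\mathfrak l(z)=\Ad(z^{x/m})\mathfrak l$. By induction on the degree, one finds series $U$ of positive degree and $\mathsf h\in\mathfrak l(z)$, in powers of $z^{-1}$, such that
$$
e^{\ad U}(T+f+q+zE)=T+f+zE+\mathsf h .
$$
The \emph{Hamiltonians of the hierarchy} are the classes modulo $T$ of
$$
h_{n,\xi}=\Res z^{-1}(\xi(z),\mathsf h),\qquad \xi\in\mathfrak a_n .
$$
They have conformal weight $n+1$; see \cite{DS,GHM,DKV,DJKV}.

\begin{lem}\label{resolvent}
Let $\mathcal Y$ be a $\g$-valued formal series in $q$ and its $T$-derivatives, whose coefficients are finite sums of powers of $z$. Suppose that $\mathcal Y$ commutes with $T+f+q+zE$ and has constant term $\xi(z)$. Then the variation of $h_{n,\xi}$ is $\Res z^{-1}(\mathcal Y,\delta q)$ modulo $T$.
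\end{lem}

\begin{proof}
The variation of $\mathsf h$ is $e^{\ad U}\delta q$ plus a commutator with $T+f+zE+\mathsf h$. This operator commutes with $\xi(z)$. So the assertion holds for the series $\mathcal Y=e^{-\ad U}\xi(z)$, and it remains to prove that $\mathcal Y$ is unique.

Let $\mathcal Y'$ be the part of lowest degree in $q$ of the difference of two solutions. This degree is positive, and $(T+\ad(f+zE))\mathcal Y'=0$. The component of $\mathcal Y'$ on which $\ad(f+zE)$ is invertible vanishes, as one sees from its term of lowest order. The remaining component is killed by a power of $T$, so it vanishes too.
\end{proof}

\section{Integrals of motion of $\W$-algebras}\label{W}

We recall the BRST complex $\BB$ of \cite{KRW,KW}, with all brackets multiplied by $\hbar=1/k$. It is generated by three sets of fields:
\begin{itemize}
\item currents $J_u=(J,u)$, $u\in\g$, with
$$
[J_{u,p},J_{u',p'}]=\hbar\big(J_{[u,u'],p+p'}+p\,\delta_{p,-p'}(u,u')\big);
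$$
\item even fields $\Phi_u$, $u\in\g_{1/2}$, with $(\Phi_u)_{(0)}\Phi_{u'}=-\hbar(f,[u,u'])$;
\item odd ghosts $\psi_u$, $u\in\n$, of degree $-1$, and the dual $\n$-valued ghost $\psi^*$, of degree $1$.
\end{itemize}
We put $\Phi_u=0$ for $u\in\g_{\geq1}$. The constraints are $\wt J_u=J_u-(f,u)+\Phi_u$ for $u\in\n$. The differential $\mathsf d$ is $\hbar^{-1}$ times the zero mode of the sum of $\wt J_{\psi^*}$ and the usual cubic ghost term. The complex is graded by the conformal weight $\Delta$. For $u\in\g_i$ the fields $J_u$ and $\psi_u$ have weight $1-i$, and the dual ghost has weight $i$. The fields $\Phi_u$ have weight $\frac12$.

By \cite{KW}, there is a subcomplex $\BB^-$, freely generated as a vertex algebra by $\Phi$, $\psi^*$ and the currents $J_u$, $u\in\g_{\leq0}$, corrected by terms bilinear in the ghosts. Its cohomology lies in degree zero and is the $\W$-algebra, which we denote by $\W$. The weight spaces $\W_\Delta$ are free $R$-modules of finite rank. Restriction to the \emph{slice}
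$$
J=f+q,\quad q\in\g^e,\qquad \Phi=\psi=\psi^*=0
$$
identifies $\W/\hbar\W$ with the classical $\W$-algebra (see also \cite{DK}). After $\hbar$ is inverted, multiplying each generator of weight $\Delta$ by $\hbar^{-\Delta}$ turns $\W$ into the usual $\W^k(\g,f)$. The quotient $\W/T\W$ is a Lie algebra under $\hbar^{-1}X_{(0)}Y$.

Identify $\BB$ with a polynomial superalgebra by symmetrization. Let $\wh\BB$ be the algebra of all formal series in $J-f$, $\Phi$, $\psi$, $\psi^*$ and their derivatives. As in Section \ref{gaudin}, in each order the operations are bidifferential operators. So they extend to $\wh\BB$, and each coefficient of the result depends on finitely many coefficients of the arguments.

\begin{lem}\label{completion}
For $\Delta>1$, the inclusion $\W\subset\wh\BB$ induces an isomorphism
$$
\W_\Delta/T\W_{\Delta-1}\simeq H^0\big(\wh\BB_\Delta/T\wh\BB_{\Delta-1}\big).
$$
\end{lem}

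\begin{proof}
Filter by the order, and then by the polynomial degree. These filtrations are complete on $\wh\BB_\Delta$ and finite on $\BB^-_\Delta$. The associated graded complexes are the free differential superalgebras on the linear complexes
$$
\n\to\g\oplus\g_{1/2}\to\n^*\qquad\text{and}\qquad \g_{\leq0}\oplus\g_{1/2}\to\n^* .
$$
The first arrow is $u\mapsto(u,u_{1/2})$. The other arrows send $(u,u')$ to $(f,[\,\cdot\,,u-u'])$. The inclusion of the second complex in the first is a quasi-isomorphism, and the cohomology of both is the centralizer $\g^f$ in degree zero. Hence $H^\bullet(\wh\BB_\Delta)=\W_\Delta$. Since $T$ is injective in non-zero weight, the long exact sequence gives the result.
\end{proof}

Next we map $\V_z$ to $\BB$. Define a $\g_{1/2}$-valued field $\phi$ by $\Phi_u=-(f,[u,\phi])$, and put $\chi=e^{-\ad\phi}E$. Since $\g_{\geq1}$ is an ideal of $\n$ which kills $E$, the operators $\ad u$, $u\in\g_{1/2}$, commute on the $\n$-module generated by $E$. So $\chi$ depends only on the class of $\phi$ modulo the centralizer of $E$. This centralizer is coisotropic, and therefore the components of $\chi$ commute with each other. The constraint $\wt J_u$ acts on them by $\chi\mapsto\hbar[\chi,u]$.

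It follows from \eqref{rel} that the substitution
$$
\ev:\qquad I(z)\mapsto J/z+\chi,\qquad \vp(z)\mapsto1/z
$$
defines a homomorphism of vertex algebras, for one point or for two. It commutes with symmetrization. It also intertwines the operators $J_{u,p}$ of Lemma \ref{normal}(3), for $u\in\n$, with the modes of $\wt J_u$. Hence
\begin{equation}\label{dQ}
\mathsf d\ev X=\ev(QX)\big|_{\la=\psi^*},
\end{equation}
where $\psi^*$ does not depend on $z$.

At $z=1$ the constant term of $\ev I(z)$ is $f+E$, which lies over $v_0$. So $\ev$ extends to states with coefficients in $\OO$, and takes values in power series in $z-1$ over $\wh\BB$. Let $z^{-\Delta/m}$ be the operator which multiplies each monomial of weight $\Delta$ by this power of $z$. Then
\begin{equation}\label{scaling}
\ev I(z)=z^{1/m-1}\Ad(z^{x/m})\,z^{-\Delta/m}\ev I(1).
\end{equation}
Therefore, if $X$ has coefficients in $\mathcal K$, each monomial occurs in $\ev X$ with a coefficient which is a finite sum of powers $z^\gamma$, $\gamma\in R$. We let $\Res$ denote the coefficient of $z^{-1}$. Since $z^{-\nu}\ev DX=\pa_z(z^{-\nu}\ev X)$, the map $X\mapsto\Res z^{-\nu}\ev X$ kills the image of $D$.

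\begin{thm}\label{main}
Let $\g$ be a simple Lie algebra, $f$ a non-zero nilpotent element and $E$ an admissible element. For all $n\in\frac12\Z_{>0}$ and $\xi\in\mathfrak a_n$ there are classes
$$
\mathbf I_{n,\xi}\in\W_{n+1}/T\W_n,
$$
linear in $\xi$, which commute with each other and which reduce modulo $\hbar$ to the Drinfeld--Sokolov Hamiltonians $h_{n,\xi}$.
\end{thm}

\begin{proof}
It suffices to let $\xi$ run through a basis of each $\mathfrak a_n$. Apply Theorem \ref{existence} to $\xi$ and to the unit
\begin{equation}\label{nu}
\nu=-\frac n{m+d\,\hbar\hv},
\end{equation}
and put $X=\Res z^{-\nu}\ev\wt S$. We show in turn that $X$ has the right weight, that it defines a class in $\W/T\W$, that these classes commute, and that they have the right limit.

The component $\wt S_r$ is $G$-invariant, of degree $\gamma_0-r$, order $r$ and $z$-weight $r$. So \eqref{scaling} and \eqref{nu} give
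$$
z^{-\nu}\ev\wt S=z^{-1+(n+1-\Delta)/m}\big(\ev\wt S\,\big|_{z=1}\big).
$$
Thus $X$ has weight $n+1$. By \eqref{dQ} and $Q\wt S\equiv0$, we have $\mathsf dX\in T\wh\BB[\hbar^{-1}]$.

Put $\mathcal Y=z^{-\nu}\ev(\delta\wt S/\delta I)$. By the chain rule, the variation of $X$ is
\begin{equation}\label{variation}
\Res\big(\mathcal Y,\;z^{-1}\delta J+\delta\chi\big)\pmod T .
\end{equation}
Since $\delta\wt S/\delta I=\delta S/\delta I$, the series $\mathcal Y$ has no pole at $\hbar=0$. By the homotopy formula, $X$ is equal modulo $T$ to an element of $\wh\BB_{n+1}$. As $T$ is defined over $\C$, we have $T\wh\BB[\hbar^{-1}]\cap\wh\BB=T\wh\BB$. So this element is $\mathsf d$-closed modulo $T$, and Lemma \ref{completion} yields a class $\mathbf I_{n,\xi}\in\W_{n+1}/T\W_n$.

Let $X'$ correspond to $(n',\xi')$. Then $\nu+\nu'\neq0$, so Theorem \ref{commute} applies. Evaluate that identity and multiply it by $y^{-\nu}z^{-\nu'}$. The coefficient of each monomial is a finite sum of terms $y^\gamma z^{\gamma'}(y-z)^{-p}$. Expand in powers of $z/y$ and take the coefficient of $y^{-1}z^{-1}$. This kills the derivatives in $y$ and in $z$, so $X_{(0)}X'$ lies in the image of $T$. By Lemma \ref{completion}, the classes $\mathbf I_{n,\xi}$ and $\mathbf I_{n',\xi'}$ commute.

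Finally, set $\hbar=0$ and restrict to the slice, on which $\mathsf d$-exact elements vanish. By Lemma \ref{normal}(2), the relation $QS\equiv0$ becomes
$$
[\vp T+I,\;\delta S/\delta I]=0 .
$$
So $\mathcal Y$ commutes with $T+f+q+zE$. Only $S_0=P$ contributes to its constant term, which is therefore $z^{n/m}\Ad(z^{x/m})\nabla P(f+E)$. The point $f+E$ lies in $\mathfrak l$, and so does the gradient of $P$ at this point. By Lemma \ref{period} and Chevalley's theorem for $\mathfrak l$, the restriction of $P$ to $\mathfrak l$ near $f+E$ is the linear function $(\,\cdot\,,\xi)$. Hence the constant term of $\mathcal Y$ is $\xi(z)$.

By Lemma \ref{resolvent} and \eqref{variation}, the reduction of $\mathbf I_{n,\xi}$ and the Hamiltonian $h_{n,\xi}$ have the same variation. Both have positive weight, so they are equal modulo $T$.
\end{proof}

\begin{cor}\label{all levels}
For every $k\in\C$, the Lie algebra $\W^k(\g,f)/T\W^k(\g,f)$ has a graded abelian subalgebra whose component of weight $n+1$ has dimension at least that of the span of the $h_{n,\xi}$, $\xi\in\mathfrak a_n$.
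\end{cor}

\begin{proof}
By \cite{KW}, the weight spaces of these Lie algebras are the fibers of free $\C[k]$-modules of finite rank, and the bracket is polynomial in $k$. Intersect each of these modules with the $\C(k)$-span of the rescaled classes $\mathbf I_{n,\xi}$. By Theorem \ref{main}, we obtain commuting direct summands of at least the stated rank. Now specialize $k$.
\end{proof}

The theorem of \cite{DJKV} states that, outside one orbit in $G_2$, one in $F_4$ and five in $E_8$, every non-zero nilpotent $f$ has an admissible $E$ for which the $h_{n,\xi}$ span an infinite-dimensional space. Theorem \ref{main} quantizes all of these hierarchies. For the seven remaining orbits it applies to any admissible $E$, but we do not claim that it produces a non-trivial family.

\begin{remark}
At $q=0$ the eigenvalues of the Lax matrix are given by $a=z^{1/m-1}\La$. There the matrix $\sA$ equals
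$$
\frac{m+d\,\hbar\hv}{mz}\,\big((\nabla P_i,\nabla P_j)\big).
$$
So the leading part of the first differential is the de Rham differential of \cite{FT}, multiplied by a factor which vanishes at $k=-d\hv/(d+1)$. This value, which is the pole of \eqref{nu}, takes the place of the critical level.
\end{remark}

\end{document}
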